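\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}

\begin{document}

\title{Stable magnetic fields in gaseous stars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study magnetic equilibria of self-gravitating stars in ideal magnetohydrodynamics. We prove that a spherical star of ideal gas, with adiabatic exponent above $4/3$ and satisfying Schwarzschild's criterion, can carry a stable magnetic field in any prescribed interior layer. The equilibria are linearly stable against all three-dimensional displacements. They are also nonlinearly orbitally stable under dynamically accessible perturbations, for as long as the solution is classical and the magnetized gas does not cavitate. Such equilibria have been sought since Prendergast's work in 1956, and the evidence for their stability has been numerical. The proof combines magnetic helicity with the conserved magnetic flux through surfaces of constant entropy. In the opposite direction, we prove that a twisted torus field confined to the core of a barotropic star is unstable.
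\end{abstract}

\section{Introduction}

Let a perfectly conducting, self-gravitating gas be governed by the 3D ideal magnetohydrodynamic (MHD) system
\begin{gather}
\rho_t+\nabla\cdot(\rho u)=0,\qquad K_t+u\cdot\nabla K=0,\label{mhd1}\\
\rho(u_t+u\cdot\nabla u)=-\nabla P-\rho\nabla V+(\curl B)\times B,\qquad V=-|x|^{-1}*\rho,\label{mhd2}\\
B_t=\curl(u\times B),\qquad \nabla\cdot B=0 .\label{mhd3}
\end{gather}
Here $\rho\ge0$ is the density, $u$ the velocity, $B$ the magnetic field and $V$ the gravitational potential. The pressure is $P=K\rho^\Gamma$, where $K$ is an increasing function of the specific entropy. The gas is surrounded by vacuum.

We start from a spherical star without a field, and describe it by the relation $P=p(\rho)$ that holds along its radius. As in Lin and Zeng \cite{LZ}, but with more smoothness, we assume
\begin{equation}\label{p}
p\in C^\infty(0,\infty),\quad p(0+)=0,\quad p'>0,\quad \lim_{s\to0+}s^{1-\gamma_0}p'(s)\in(0,\infty)
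\end{equation}
for some $\gamma_0\in(\frac65,2)$. Let $\rho_\mu(|x|)$ be a static solution for this pressure law, with center density $\mu$, positive in $S_\mu=\{|x|<R\}$ and zero outside. It solves \eqref{mhd1}--\eqref{mhd3} with $u=B=0$ and $K=p(\rho_\mu)\rho_\mu^{-\Gamma}$. Our stability assumptions are
\begin{equation}\label{schw}
\Gamma>\tfrac43,\qquad s\,p'(s)<\Gamma p(s)\quad\text{for }0<s\le\mu .
\end{equation}
The second one is Schwarzschild's criterion: the entropy increases outward.

We use spherical coordinates $(r,\theta,\varphi)$ and write $\varpi=r\sin\theta$. Fix any layer $\Omega=\{r_1<r<r_2\}$ with $0<r_1<r_2<R$, and an integer $N\ge12$. Set
\[
\tau_0=\frac{r_1^{-3}-r^{-3}}{r_1^{-3}-r_2^{-3}},\qquad U_0=\big(\tau_0(1-\tau_0)\big)^N\ \text{ in }\Omega,\qquad U_0=0\ \text{ elsewhere}.
\]
Fix also $\lambda>0$ so large that
\begin{equation}\label{j0}
j_0:=U_0''+\frac4rU_0'+\lambda^2U_0>0\quad\text{in }\Omega .
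\end{equation}
This is possible because $U_0''+4U_0'/r>0$ near $\partial\Omega$. To leading order, our magnetic field is a small multiple of the mixed poloidal--toroidal field
\begin{equation}\label{b0}
b_0=\curl(U_0\,e_3\times x)+\lambda U_0\,e_3\times x .
\end{equation}

Let $(\rho_\ep,K_\ep,B_\ep)$ be an equilibrium occupying a domain $S_\ep$. A state $(\rho,K,B)$ is called \emph{accessible} if there is a $C^1$ embedding $\eta:\overline{S_\ep}\to\R^3$ with $J=\det D\eta>0$ such that
\begin{equation}\label{acc}
\rho\circ\eta=\rho_\ep/J,\qquad K\circ\eta=K_\ep,\qquad B\circ\eta=D\eta\,B_\ep/J .
\end{equation}
The map $\eta$ need not be symmetric or close to the identity. The flow preserves the class of accessible states. The potential energy is
\[
E=\int\Big(\frac{K\rho^\Gamma}{\Gamma-1}+\frac12\rho V+\frac12|B|^2\Big)dx ,
\]
and $E_\ep$ is its value at the equilibrium. We measure the distance from the equilibrium by
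\[
\dist^2=\inf\big\{\CD+\|B-B_\ep\|_{L^2}^2\big\},
\]
where the infimum is over all translations and rotations of the state. The quantity $\CD\ge0$ is the relative internal energy, defined in \eqref{d}. When small, it controls $\|\rho-\rho_\ep\|_{L^1}^2$, $\|\nabla(V-V_\ep)\|_{L^2}^2$, and the entropy perturbation inside the star. The main result is that there are magnetic stars which minimize the energy locally.

\begin{theorem}\label{T1}
Assume \eqref{p}--\eqref{j0}. There are $\ep_0,c>0$ such that for each $\ep\in(0,\ep_0]$ the system \eqref{mhd1}--\eqref{mhd3} has an axisymmetric static solution $(\rho_\ep,K_\ep,B_\ep)$ with the following properties.

(i) It is $C^{N-4}$ inside the star, and $B_\ep$ has compact support there. As $\ep\to0$, we have $\rho_\ep\to\rho_\mu$ uniformly and $\ep^{-1}B_\ep\to b_0$ in $C^1$.

(ii) For every $\kappa\in(0,1]$ there is $\delta=\delta(\ep,\kappa)>0$ such that every accessible state with $\dist\le\delta$ and $\rho\ge\kappa$ on $\supp B$ satisfies
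\begin{equation}\label{main}
E-E_\ep\ge c\,\dist^2 .
\end{equation}
\end{theorem}

For a smooth displacement field $\xi$, let $\delta^2E(\xi)$ be the second derivative of $E$ at $s=0$ along $\eta=\mathrm{id}+s\xi$. This is the quadratic form of the MHD energy principle \cite{BFKK}. A classical solution will mean a solution whose flow map is a continuous curve of $C^1$ embeddings and whose total energy does not increase. See the Appendix for both notions.

\begin{theorem}\label{T2}
The magnetic stars of Theorem \ref{T1} are stable in the following senses.

(i) (Linear stability) For every smooth displacement $\xi$,
\begin{equation}\label{lin}
\delta^2E(\xi)\ge2c\,\inf_Z\big\|\curl\big((\xi-Z)\times B_\ep\big)\big\|_{L^2}^2\ge0,
\end{equation}
where $Z$ ranges over infinitesimal rigid motions. The linearized system has no growing modes. Its kinetic energy, and its magnetic perturbation modulo rigid motions, stay bounded for all time.

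(ii) (Nonlinear stability) Consider a classical solution on $[0,T)$, $T\le\infty$, with accessible initial state and with $\rho\ge\kappa$ on $\supp B$ for $t<T$. Suppose that initially $\dist<\delta$ and $\mathcal E_0:=\frac12\int\rho|u|^2+E-E_\ep<c\delta^2$. Then
\[
\frac12\int\rho|u|^2dx+c\,\dist^2\le\mathcal E_0\qquad\text{for all }t\in[0,T).
\]
\end{theorem}

The initial conditions in (ii) hold whenever the initial displacement is small in $C^1$ and the kinetic energy is small. The condition $\Gamma>\frac43$ cannot be relaxed. Indeed, under a dilation by a factor $s$ the internal energy $E_{\rm int}$ scales like $s^{3-3\Gamma}$, while the gravitational and magnetic energies scale like $s^{-1}$. At any equilibrium the second variation in this direction is therefore $3(\Gamma-1)(3\Gamma-4)E_{\rm int}$.

The entropy gradient is just as essential to the proof. The next theorem shows that, without it, a large class of fields is unstable.

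\begin{theorem}\label{T3}
Let the gas be barotropic, $P=p(\rho)$, with $p$ as in \eqref{p}. Let $(\rho,B)$ be a static solution, where $\rho$ is continuous, compactly supported and $C^2$ in $S=\{\rho>0\}$, and $0\ne B\in C_c^2(S)$. Assume:

(a) $\rho(-x)=\rho(x)$, and every $f\in L^2_{\rm loc}(S)$ with $B\cdot\nabla f=0$ in $S$ and $\nabla f=0$ in $S\setminus\supp B$ satisfies $f(-x)=f(x)$;

(b) on $\supp B$, each eigenvalue of $-\nabla^2\log\rho$ is less than the sum of the other two.

\noindent Then $\delta^2E(\xi)<0$ for some displacement $\xi$.
\end{theorem}

Condition (a) holds for the usual twisted torus fields, and (b) holds in the core of a nearly spherical star; see Section \ref{S:ex}.

The stability theory of stars without a field is well developed. The linear theory of convectively stable stars goes back to Lebovitz \cite{Leb}; see \cite{LWZ2} for a recent treatment. Lin and Zeng \cite{LZ} proved the turning point principle for barotropic stars, and named rotating, relativistic and magnetic stars as further applications of their Hamiltonian approach. The first two were taken up in \cite{LW,HL}. Conditional nonlinear stability was proved in \cite{Rein,LWZ}. Magnetic stars were constructed in \cite{FLS,JSW}.

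Whether a fluid star can hold a stable magnetic field is an old question. It underlies the explanation of the long-lived fields of A stars and white dwarfs as fossil fields \cite{BS17}. The analytical results have mostly been negative. Purely toroidal fields are unstable \cite{Tay}, and so are purely poloidal ones \cite{MT,Wri,FR}. Prendergast \cite{Pre} found a mixed equilibrium in 1956, and mixed fields have been the candidates ever since. Braithwaite and Spruit \cite{BS04} saw stable twisted tori emerge in simulations. Duez, Braithwaite and Mathis \cite{DBM} found numerically that a generalization \cite{DM} of Prendergast's field is stable in a stratified star. The analytical studies \cite{Tay80,ARMM} give conditions for stability against particular displacements. To our knowledge, no magnetic star had been proved stable against all displacements, even at the linear level.

Reisenegger \cite{Rei} argued that stable stratification is the decisive ingredient. The simulations in \cite{LJ,Mit} support the conjecture that barotropic stars have no stable fields at all. Theorems \ref{T1} and \ref{T2} prove that stratification is sufficient. Theorem \ref{T3} proves the conjecture for the fields that it covers, but not in general.

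Our results have several limits. The fields are weak and buried inside the star. The nonlinear statement is conditional: we prove neither global existence nor the lower bound on the density of the magnetized gas. Finally, the conductivity is infinite, and resistive instabilities such as the one found in \cite{Kau} are not addressed.

We now describe the proof, which uses the energy--Casimir method of Arnold \cite{Arn,HMRW}. In a rigid conducting container, a field that minimizes the magnetic energy at fixed helicity is stable \cite{Wol}. This argument fails in a star. Such a minimizer is force free, and the virial identity shows that no compactly supported field is force free. Moreover, a field of given helicity lowers its energy by expanding. A second invariant has to replace the wall.

We use the magnetic analogue of Ertel's potential vorticity, $\rho^{-1}B\cdot\nabla K$, which is constant along particle paths \cite{Hide}. Stratification keeps the surfaces of constant entropy almost spherical. This invariant then lets us add to the energy a term $\frac12\int\omega(r)B_r^2$ with an essentially free weight $\omega\ge0$. The main observation is that, for one weight $\omega$ which blows up on $\partial\Omega$, the field \eqref{b0} is the ground state of the modified problem. Like the fields in \cite{Pre,DM}, it has a toroidal part proportional to its flux function.

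Two difficulties remain. First, the field deforms the star, and the argument needs the edge of the field to be exactly a surface of constant entropy. We build this into the construction of the equilibrium. Second, the invariant contains $\nabla K$, which the energy does not control. We use it only through a Legendre transform, so that the derivative falls on a smooth test function.

Section \ref{S2} solves the limiting variational problem in a spherical layer. Section \ref{S3} constructs the equilibria and their Lagrange multipliers, proves the three theorems, and ends with examples. The Appendix collects the facts about the Lagrangian formulation that we use.

\section{Magnetic energy and helicity in a spherical layer}\label{S2}

For an axisymmetric function $U$, put $A=\varpi^2U$ and
\[
b[U]=\curl(U\,e_3\times x)+\lambda U\,e_3\times x=\nabla A\times\nabla\varphi+\lambda A\nabla\varphi .
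\]
Let $\Delta_5=\partial_\varpi^2+3\varpi^{-1}\partial_\varpi+\partial_{x_3}^2$, which is the Laplacian of $\R^5=\R^4\times\R$ on functions of $(\varpi,x_3)$. Since $\curl(\nabla A\times\nabla\varphi)=-\varpi^2\Delta_5U\,\nabla\varphi$, the field $b=b[U]$ satisfies
\begin{equation}\label{GS}
\curl b=\lambda b-j\,e_3\times x,\qquad(\curl b)\times b=-j\nabla A,\qquad j:=\Delta_5U+\lambda^2U .
\end{equation}
For $U=U_0$ we have $b=b_0$ and $j=j_0$.

The helicity is $H(\beta)=H(\beta,\beta)$, where
\begin{equation}\label{H}
H(\beta,\beta')=\int\beta\cdot\curl(-\Delta)^{-1}\beta'\,dx,\qquad|H(\beta,\beta')|\le C\|\beta\|_{L^{6/5}}\|\beta'\|_{L^2}.
\end{equation}
This form is symmetric. By Rellich's theorem it is weakly continuous on $L^2$ fields supported in a fixed bounded set. Let $b^i$ be the field \eqref{b0} with $e_3$ replaced by $e_i$, and define
\[
\omega(r)=\frac{r^2j_0(r)}{2U_0(r)}>0,\qquad r_1<r<r_2 .
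\]

\begin{proposition}\label{P:gs}
Let $\beta\in L^2(\R^3)$ be divergence free and vanish outside $\Omega$, and let $\beta_r=\beta\cdot e_r$. Then
\[
Q(\beta):=\|\beta\|_{L^2}^2-\lambda H(\beta)+\int_\Omega\omega\beta_r^2\,dx\ge0 .
\]
Equality holds if and only if $\beta\in\operatorname{span}\{b^1,b^2,b^3\}$. Moreover, $H(b_0)>0$.
\end{proposition}

\begin{proof}
Expand $\beta$ in real orthonormal spherical harmonics $Y$ of degrees $l\ge1$. Writing $\ell=l(l+1)$, we have
\begin{align*}
\beta&=\sum_Y\big[\curl\curl(S(r)Ye_r)+\curl(T(r)Ye_r)\big]\\
&=\sum_Y\Big[\frac{\ell S}{r^2}Ye_r+\frac{S'}r\nabla_{\mathbb S^2}Y+\frac Tr\nabla_{\mathbb S^2}Y\times e_r\Big],
\end{align*}
with $S\in H_0^1(r_1,r_2)$ and $T\in L^2(r_1,r_2)$ depending on $Y$. A vector potential is $\sum[\curl(SYe_r)+TYe_r]$. Hence
\[
\|\beta\|_{L^2}^2=\sum\ell\int\Big(S'^2+\frac{\ell S^2}{r^2}+T^2\Big)dr,\qquad H(\beta)=2\sum\ell\int ST\,dr .
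\]
The function $S_0=r^2U_0$ is positive in $(r_1,r_2)$. By \eqref{j0} it solves $S_0''=\big(2(1+\omega)r^{-2}-\lambda^2\big)S_0$. Therefore
\[
Q(\beta)=\sum\ell\int\Big[(T-\lambda S)^2+S'^2+\frac{S_0''}{S_0}S^2+(\ell-2)\frac{1+\omega}{r^2}S^2\Big]dr .
\]
For $S\in C_c^\infty(r_1,r_2)$, integration by parts gives
\[
\int\Big(S'^2+\frac{S_0''}{S_0}S^2\Big)dr=\int S_0^2\,\big|(S/S_0)'\big|^2dr .
\]
Both $|S_0''/S_0|$ and $|S_0'/S_0|^2$ are at most a constant times the inverse square of the distance to the endpoints. By Hardy's inequality, the identity extends to $H_0^1$. Thus $Q\ge0$. Equality requires that only $l=1$ occurs, with $S$ a multiple of $S_0$ and $T=\lambda S$. These are the combinations of the $b^i$. For $b_0$ we have $T=\lambda S$, so $H(b_0)>0$.
\end{proof}

\section{Stability of magnetic stars}\label{S3}

The star $\rho_\mu$ depends only on $p|_{(0,\mu]}$. After changing $p$ beyond a neighborhood of $\mu$, we may assume that $sp'(s)<\Gamma p(s)$ for all $s>0$, and that $p$ is a multiple of $s^{5/4}$ for large $s$. Then $\CK(\sigma)=p(\sigma)\sigma^{-\Gamma}$ has negative derivative. We label the entropy by $\sigma$, where $K=\CK(\sigma)$, and we put $\sigma=0$ in the vacuum. In the spherical star $\sigma=\rho_\mu$. All states below will have $0\le\sigma\le2\mu$.

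Define $\Phi$ by $\Phi(0)=\Phi'(0)=0$ and $\Phi''(s)=p'(s)/s$. Let $F\in C^1(\R)$ be the inverse of $\Phi'$, extended by zero to negative arguments. Then $\rho_\mu=F(v_\mu-V_\mu)$, where $v_\mu=\Phi'(\mu)+V_\mu(0)<0$ is the surface potential. On $L^2(S_\mu,\Phi''(\rho_\mu)dx)$ consider the form
\[
\langle L_\mu\tilde\rho,\tilde\rho\rangle=\int\Phi''(\rho_\mu)\tilde\rho^2dx-\frac1{4\pi}\int|\nabla\tilde V|^2dx,\qquad\tilde V=-|x|^{-1}*\tilde\rho .
\]
We use the Antonov--Lebovitz theorem in the following form \cite[Section 3.2]{LZ}.

\medskip
\noindent\textbf{(AL)} \emph{On functions with zero spherical means, $L_\mu\ge0$, and its kernel is spanned by $\partial_i\rho_\mu$, $i=1,2,3$. The operator $-\Delta-4\pi F'(v_\mu-V_\mu)$ has no kernel in $\dot H^1(\R^3)$ among spherical harmonics of degree $l\ge2$.}

\subsection{Existence of magnetic stars}

We call a function \emph{symmetric} if it is axisymmetric and even in $x_3$. Put $m=N-4\ge8$ and $\sigma_i=\rho_\mu(r_i)$, so that $\sigma_2<\sigma_1$. Fix a closed shell $\CS\subset S_\mu\setminus\{0\}$ that contains $\overline\Omega$ in its interior. We use the standard fact that a function of $(\varpi,x_3)$, even in $\varpi$, has equivalent H\"older norms as a function on $\R^2$, $\R^3$ or $\R^5$.

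\begin{lemma}\label{L:ex}
For small $\ep$ there is a static solution with $B_\ep=\ep b_\ep$, $b_\ep=b[U_\ep]$, and with $\rho_\ep,\sigma_\ep,V_\ep,U_\ep$ symmetric. Let $v_\ep=\Phi'(\mu)+V_\ep(0)$, $\bar\rho=F(v_\ep-V_\ep)$ and $\Omega_\ep=\{\sigma_2<\bar\rho<\sigma_1\}$. Then:

(i) $V_\ep-V_\mu=O(\ep^2)$ in $L^\infty(\R^3)$ and in $C^{m+2,1/2}(\CS)$.

(ii) $\rho_\ep-\bar\rho$ and $\sigma_\ep-\bar\rho$ vanish outside $\Omega_\ep$ and are $O(\ep^2)$ in $C^m(\R^3)$.

(iii) $U_\ep=(\tau(1-\tau))^N$ in $\Omega_\ep$ and $U_\ep=0$ elsewhere. Here $\Delta_5\tau=0$ in $\Omega_\ep$, with $\tau=0$ on the inner boundary and $\tau=1$ on the outer one. After a radial stretching of $\Omega_\ep$ onto $\Omega$, we have $\tau\to\tau_0$ in $C^{m+2}(\overline\Omega)$ as $\ep\to0$.
\end{lemma}

\begin{proof}
\textit{Step 1. The potential for a given density correction.} For a small continuous symmetric function $h$ supported in $\CS$, we solve
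\begin{equation}\label{Veq}
V+|x|^{-1}*\big(\mathbf 1_{\{|x|\le2R\}}F(\Phi'(\mu)+V(0)-V)+h\big)=0
\end{equation}
among continuous symmetric functions on $\{|x|\le2R\}$. The left side is $C^1$ in $(V,h)$. Its derivative in $V$ at $(V_\mu,0)$ is the identity plus a compact operator.

An element $\tilde V$ of the kernel extends to a function in $\dot H^1$ with
\[
\Delta\tilde V=4\pi F'(v_\mu-V_\mu)\,(\tilde V(0)-\tilde V).
\]
The radial part of $\tilde V(0)-\tilde V$ solves a regular radial ODE with zero data at the origin. So the radial part of $\tilde V$ is constant, and hence zero. Odd harmonics are excluded by symmetry, and those with $l\ge2$ by (AL).

The implicit function theorem gives a solution $V=V[h]$ with $\|V-V_\mu\|_{L^\infty}\le C\|h\|_{L^\infty}$. We extend it to $\R^3$ by \eqref{Veq}. The cutoff can be dropped, since $V>\Phi'(\mu)+V(0)$ for $|x|\ge2R$ by the maximum principle. As $F$ is smooth for positive arguments, interior Schauder estimates give
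\begin{equation}\label{Vest}
\|V[h]-V_\mu\|_{C^{m+2,1/2}(\CS)}\le C\|h\|_{C^{m,1/2}}
\end{equation}
when the right side is small.

\textit{Step 2. The field for a given potential.} Let $V$ be as above and $\bar\rho=F(\Phi'(\mu)+V(0)-V)$. The set $\{\sigma_2<\bar\rho<\sigma_1\}$ is a shell close to $\Omega$, bounded by two level surfaces of $V$. Define $\tau$ and $U$ on it as in (iii). Schauder estimates in $\R^5$ bound $\tau$ in $C^{m+2,1/2}$ up to the boundary. Regarding $U$ as a function of $\tau$, we have
\begin{equation}\label{j}
j=U''(\tau)|\nabla\tau|^2+\lambda^2U(\tau).
\end{equation}
This formula contains no second derivatives of $\tau$. Since $N-2=m+2$, the one-form $j\,dA$, extended by zero, is bounded in $C^{m+1,1/2}$.

Use $(V,\theta)$ as coordinates in the meridian section of $\CS$, and write $j\,dA=\alpha_1dV+\alpha_2d\theta$. Put
\[
\Pi=\int_0^\theta\alpha_2\,d\theta',\qquad\varrho=\alpha_1-\partial_V\Pi,\qquad\text{so that}\qquad j\,dA=d\Pi+\varrho\,dV .
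\]
The coefficient $\alpha_2$ is odd about $\theta=0,\frac\pi2,\pi$. Hence $\Pi$ and $\varrho$ are symmetric. They vanish outside the shell, because its boundaries are level sets of $V$. Both are bounded in $C^{m,1/2}$ by a constant $C_1$, uniformly for small $h$.

\textit{Step 3. The fixed point.} Consider the symmetric functions $h$ supported in $\CS$ with $\|h\|_{C^{m,1/2}}\le C_1\ep^2$. They form a convex compact subset of $C^0$. For small $\ep$, the map $h\mapsto-\ep^2\varrho[V[h]]$ sends this set into itself. It is continuous in $C^0$, by interpolation and the uniqueness of $\tau$. Schauder's theorem gives a fixed point. With the corresponding $V_\ep$, put
\[
\rho_\ep=\bar\rho-\ep^2\varrho,\qquad P_\ep=p(\bar\rho)-\ep^2\Pi,\qquad\CK(\sigma_\ep)=P_\ep\rho_\ep^{-\Gamma}.
\]
Since $\nabla p(\bar\rho)=-\bar\rho\nabla V_\ep$, we obtain
\[
\nabla P_\ep+\rho_\ep\nabla V_\ep=-\ep^2j\nabla A=(\curl B_\ep)\times B_\ep
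\]
from \eqref{GS}. Statements (i) and (ii) follow from \eqref{Vest} and $\CK'<0$. The convergence in (iii) follows by compactness, since $\Delta_5\tau_0=0$.
\end{proof}

This proves Theorem \ref{T1}(i). Note that $\Omega_\ep=\{\sigma_2<\sigma_\ep<\sigma_1\}$. Thus the edges of the field are surfaces of constant entropy.

\subsection{The Lagrange multipliers}

Define
\[
W(\rho,\sigma)=\Phi(\rho)+\rho D(\rho,\sigma),\qquad D(\rho,\sigma)=\int_\sigma^\rho\big(\CK(\sigma)-\CK(s)\big)s^{\Gamma-2}ds .
\]
The function $D$ vanishes on the diagonal. It increases strictly as either variable moves away from the other. From $(\Phi/\rho)'=p/\rho^2$ we get
\begin{equation}\label{W}
W=\frac{\CK(\sigma)\rho^\Gamma}{\Gamma-1}+\rho\Lambda_0(\sigma),\qquad\Lambda_0(\sigma)=\frac{\Phi(\sigma)}\sigma-\frac{\CK(\sigma)\sigma^{\Gamma-1}}{\Gamma-1}.
\end{equation}
So $\int W$ differs from the internal energy by a conserved quantity. Also $P=\rho W_\rho-W$, and therefore $\nabla P=\rho\nabla W_\rho-W_\sigma\nabla\sigma$.

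Define $w(\sigma)$ by $w(\rho_\mu(r))=\rho_\mu'^2/(\rho_\mu\omega)$ for $r_1<r<r_2$, and by zero for $\sigma\notin(\sigma_2,\sigma_1)$.

\begin{lemma}\label{L:mult}
For small $\ep$ there are a function $a_\ep(x)$ vanishing outside $\Omega_\ep$, and functions $G(\sigma,a)$ and $\Lambda(\sigma)$ vanishing for $\sigma\notin(\sigma_2,\sigma_1)$, with the following properties.

(i) Uniformly in $\ep$, $a_\ep$ is bounded in $C^1$, and $G$ and $\Lambda$ are bounded in $C^{1,1}$ on bounded sets. The function $G$ is convex in $a$, $G(\sigma,0)=0$, and $G_{aa}\to w$ uniformly as $\ep\to0$.

(ii) With all functions evaluated at $(\rho_\ep,\sigma_\ep,a_\ep)$, we have in $\Omega_\ep$
\begin{gather}
\curl b_\ep=\lambda b_\ep-\nabla a_\ep\times\nabla\sigma_\ep,\qquad b_\ep\cdot\nabla\sigma_\ep=\rho_\ep G_a,\label{EL1}\\
W_\rho+V_\ep-v_\ep+\ep^2(\Lambda-G)=0,\qquad W_\sigma+\ep^2\rho_\ep(\Lambda'-G_\sigma)=\ep^2b_\ep\cdot\nabla a_\ep .\label{EL2}
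\end{gather}
\end{lemma}

\begin{proof}
We drop the index $\ep$. Use the coordinates $(\sigma,\zeta)\in[\sigma_2,\sigma_1]\times[-1,1]$ in the layer, where $\zeta=\cos\theta$. Let $\sigma_r<0$ be the radial derivative of $\sigma$ at fixed $\theta$. In these coordinates,
\[
q:=\frac{b\cdot\nabla\sigma}\rho=-\frac{\sigma_r\,\partial_\zeta A}{\rho r^2},\qquad\nabla a\times\nabla\sigma=\frac{\sigma_r\,\partial_\zeta a}{r^2}\,e_3\times x
\]
for any axisymmetric $a$. By \eqref{GS}, the first equation in \eqref{EL1} holds for
\[
a=\int_0^\zeta\frac{r^2j}{\sigma_r}\,d\zeta' .
\]

Let $\nu=(\sigma-\sigma_2)(\sigma_1-\sigma)$. The functions $\tau(1-\tau)$ and $\nu$ vanish to first order on the same two surfaces. Their quotient is therefore positive and $C^{m-1}$ in $(\sigma,\theta)$. By \eqref{j} we can write
\[
q=\nu^N\tilde q,\qquad a=\nu^{N-2}\tilde a,
\]
where $\tilde q$ and $\tilde a$ are $C^{m-2}$ in $(\sigma,\theta)$ and even about $\theta=0,\pi$. Since $m\ge8$, they are $C^2$ in $(\sigma,\zeta)$. By Lemma \ref{L:ex} they converge in $C^2$, as $\ep\to0$, to
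\[
\frac{2\rho_\mu'U_0}{\rho_\mu\nu^N}\,\zeta\qquad\text{and}\qquad\frac{r^2j_0}{\rho_\mu'\nu^{N-2}}\,\zeta .
\]
By \eqref{j0}, both coefficients of $\zeta$ are smooth and negative on the closed interval $[\sigma_2,\sigma_1]$. Their ratio is $w/\nu^2$.

We can therefore eliminate $\zeta$ and write $\tilde q=I(\sigma,\tilde a)$, where
\[
I(\sigma,y)=\nu^{-2}w(\sigma)\,y+I_1(\sigma,y),\qquad I_1\to0\ \text{ in }C^2 .
\]
Extend $I_1$ to $[\sigma_2,\sigma_1]\times\R$ so that it still tends to zero in $C^2$ and vanishes for $|y|$ larger than a fixed constant. For $\sigma_2<\sigma<\sigma_1$ define
\[
G(\sigma,a)=\nu^{2N-2}\int_0^{a/\nu^{N-2}}I(\sigma,y)\,dy=\frac12w(\sigma)a^2+\nu^{2N-2}\int_0^{a/\nu^{N-2}}I_1(\sigma,y)\,dy .
\]
Then $G_a(\sigma,a)=q$ at the equilibrium, which is the second equation in \eqref{EL1}. For small $\ep$ we have $G_{aa}=\nu^2I_y>0$. The second derivatives $\partial_\sigma^2$, $\partial_\sigma\partial_a$, $\partial_a^2$ of the last term are $o(1)$ times $\nu^{2N-4}$, $\nu^{N-1}$, $\nu^2$ respectively. Its first derivatives vanish as $\nu\to0$, and $w$ vanishes there quadratically. This proves the claims about $G$ and $a$.

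By \eqref{EL1}, the Lorentz force of $b$ is
\[
b\times(\nabla a\times\nabla\sigma)=\rho q\nabla a-(b\cdot\nabla a)\nabla\sigma=\rho\nabla\big[G(\sigma,a)\big]-(\rho G_\sigma+b\cdot\nabla a)\nabla\sigma .
\]
The force balance thus reads
\[
\rho\nabla\big(W_\rho+V-\ep^2G\big)=\big(W_\sigma-\ep^2\rho G_\sigma-\ep^2b\cdot\nabla a\big)\nabla\sigma .
\]
The level surfaces of $\sigma$ are connected, so $W_\rho+V-\ep^2G$ is a function of $\sigma$. Calling it $v_\ep-\ep^2\Lambda(\sigma)$ gives \eqref{EL2}. Finally, $v_\ep-V=W_\rho(\bar\rho,\bar\rho)$. Hence Lemma \ref{L:ex}(ii) and the formula for $G$ show that $\Lambda$ is bounded in $C^2[\sigma_2,\sigma_1]$, and that $\Lambda$ and $\Lambda'$ vanish at the endpoints.
\end{proof}

\subsection{The relative energy}

For an accessible state, write $B=\ep b$, $\delta\rho=\rho-\rho_\ep$, and similarly $\delta\sigma$, $\delta b$, $\delta V$. The relative internal energy is $\CD=\int d\,dx$, where
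\begin{equation}\label{d}
d=\begin{cases}W(\rho,\sigma)-W(\rho_\ep,\sigma_\ep)-W_\rho(\rho_\ep,\sigma_\ep)\delta\rho-W_\sigma(\rho_\ep,\sigma_\ep)\delta\sigma&\text{in }\Omega_\ep,\\[2pt]
\Phi(\rho)-\Phi(\rho_\ep)-(v_\ep-V_\ep)\delta\rho+\rho D(\rho,\sigma)&\text{elsewhere}.\end{cases}
\end{equation}
Inside the star the second line is a special case of the first. Put $\Theta(s)=(\Gamma p(s)-sp'(s))/s^2>0$.

\begin{lemma}\label{L:d}
The following bounds hold uniformly for small $\ep$.

(i) $d\ge c\min(|\delta\rho|^2,|\delta\rho|^{6/5})$. For each $R'>R$, also $d\ge c(\rho+\rho^{6/5})$ in $\{|x|\ge R'\}$.

(ii) On each compact subset of $S_\mu$ we have $d\ge c|\delta\sigma|^2$, and
\[
d=\big(\tfrac12+o(1)\big)\big[\Phi''(\rho_\mu)|\delta\rho|^2+\Theta(\rho_\mu)|\delta\rho-\delta\sigma|^2\big]\quad\text{as }(\ep,\delta\rho,\delta\sigma)\to0 .
\]

(iii) For each $s>0$, $d\ge c_s\rho$ wherever $\sigma\ge s$ and $|\delta\sigma|\ge s$.

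(iv) If $f\in C^{1,1}[0,2\mu]$ vanishes near $0$, then
\[
\big|\rho f(\sigma)-\rho_\ep f(\sigma_\ep)-f(\sigma_\ep)\delta\rho-\rho_\ep f'(\sigma_\ep)\delta\sigma\big|\le Cd .
\]
\end{lemma}

\begin{proof}
Outside $\Omega_\ep$ we have $\sigma_\ep=\rho_\ep$. There $v_\ep-V_\ep=\Phi'(\rho_\ep)$ in the star and $v_\ep-V_\ep\le0$ in the vacuum. Moreover, $v_\ep-V_\ep\le-c$ for $|x|\ge R'$. Since $\gamma_0<2$, $\Phi''$ is bounded below on bounded intervals, and $\Phi$ grows like $\rho^{5/4}$. This gives (i) outside $\Omega_\ep$.

At a diagonal point $(s,s)$ with $s>0$, the Hessian of $W$ is the positive definite form displayed in (ii), with $s$ in place of $\rho_\mu$. Outside any neighborhood of that point, $W$ exceeds its tangent plane by at least $c(1+\rho^{6/5})$. This follows from the strict convexity of $\Phi$ and the monotonicity of $D$. Both facts are uniform for $s$ in compact subsets of $(0,2\mu)$. In $\Omega_\ep$ the point $(\rho_\ep,\sigma_\ep)$ is within $O(\ep^2)$ of the diagonal, which changes the tangent plane by $O(\ep^2)(1+\rho)$. This proves (i) and (ii).

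In $\Omega_\ep$, (iii) follows from (i) and (ii). Outside $\Omega_\ep$ there are two cases. If $|\rho-\sigma|\ge s/2$, then $D\ge c_s$. Otherwise $\rho$ is bounded and $|\delta\rho|\ge s/2$, so (i) applies.

For (iv), let $f=0$ on $[0,2s]$. Where $\sigma_\ep\ge s$, the left side is $O(|\delta\rho||\delta\sigma|+|\delta\sigma|^2)$. This is $O(d)$ by (i), (ii) and the boundedness of $\sigma$. Where $\sigma_\ep<s$, the left side is $\rho|f(\sigma)|$, and (iii) applies.
\end{proof}

Let $\Psi=\Lambda-G$. For $\alpha\in C_c^\infty(\Omega_\ep)$, let $\CT$ be the Taylor remainder
\[
\CT=\rho\Psi(\sigma,a_\ep+\alpha)-\rho\Psi-\rho_\ep(\Psi_\sigma\delta\sigma+\Psi_a\alpha),
\]
where $\Psi,\Psi_\sigma,\Psi_a$ without arguments are evaluated at $(\sigma_\ep,a_\ep)$. Define
\begin{equation}\label{R}
\begin{split}
\CR(\alpha)={}&\frac12\|\delta b\|_{L^2}^2-\frac\lambda2H(\delta b)+\int\alpha\,\delta b\cdot\nabla\sigma_\ep\,dx\\
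&-\int\delta\sigma\,(\delta b\cdot\nabla a_\ep+b\cdot\nabla\alpha)\,dx+\int\CT\,dx .
\end{split}
\end{equation}
The next inequality is the basis of the stability proof. It contains no derivative of the perturbed state.

\begin{proposition}\label{P:key}
For every accessible state and every $\alpha\in C_c^\infty(\Omega_\ep)$,
\begin{equation}\label{key}
E-E_\ep\ge\CD-\frac1{8\pi}\|\nabla\delta V\|_{L^2}^2+\ep^2\CR(\alpha).
\end{equation}
\end{proposition}

\begin{proof}
Put $a=a_\ep+\alpha$ and $q=\rho^{-1}b\cdot\nabla\sigma$. At a point $x=\eta(y)$ we have $\sigma(x)=\sigma_\ep(y)$. By the Appendix and \eqref{EL1}, we also have $q(x)=G_a(\sigma_\ep(y),a_\ep(y))$. Convexity of $G$ gives
\[
a(x)q(x)-G(\sigma(x),a(x))\le a_\ep(y)q(x)-G(\sigma_\ep(y),a_\ep(y)).
\]
Integrate against $\rho\,dx=\rho_\ep\,dy$, and integrate by parts using $\dv b=0$. It follows that
\[
-\int\big(\sigma\,b\cdot\nabla a+\rho G(\sigma,a)\big)dx
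\]
is at most its value at the equilibrium with $a=a_\ep$. The helicity and all integrals $\int\rho f(\sigma)$ have their equilibrium values. By \eqref{W}, $E-E_\ep$ is therefore at least the difference between
\[
\int\Big(W-v_\ep\rho+\frac12\rho V\Big)dx+\ep^2\Big[\frac12\|b\|_{L^2}^2-\frac\lambda2H(b)+\int\big(\rho\Psi(\sigma,a)-\sigma\,b\cdot\nabla a\big)dx\Big]
\]
and its value at $(\rho_\ep,\sigma_\ep,b_\ep,a_\ep)$.

We expand this difference. The gravitational term contributes $\int V_\ep\delta\rho-\frac1{8\pi}\|\nabla\delta V\|_{L^2}^2$. Outside $\Omega_\ep$, the term $(V_\ep-v_\ep)\delta\rho$ is already part of $d$. In $\Omega_\ep$, the terms linear in $\delta\rho$ and $\delta\sigma$ cancel by \eqref{EL2}. The terms linear in $\alpha$ add up to
\[
\ep^2\int\alpha\,(b_\ep\cdot\nabla\sigma_\ep-\rho_\ep G_a)\,dx=0 .
\]
The term linear in $\delta b$ is $\ep^2$ times its pairing with $b_\ep-\lambda\curl(-\Delta)^{-1}b_\ep-\sigma_\ep\nabla a_\ep$. This $L^2$ field is curl free by \eqref{EL1}, so the pairing vanishes. The remaining terms form the right side of \eqref{key}.
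\end{proof}

To remove the rigid motions, fix a smooth radial cutoff $\chi$ equal to $1$ on $\{|x|\le2R\}$, and set $\mathbf m(b)=\int\chi\,(b\cdot x)\,x\,dx$. Since $b^i\cdot x=2U_0x_i$, we have $\mathbf m(b^i)=m_0e_i$ with $m_0>0$. A state is called \emph{normalized} if
\begin{equation}\label{norm}
\int\chi\,x\rho\,dx=0,\qquad\mathbf m(b)\times e_3=0 .
\end{equation}
The equilibrium is normalized, by symmetry.

\subsection{Coercivity of the fluid energy}

The following lemma is a nonlinear version of the classical linear theory \cite{Leb}. For barotropic stars, compare \cite{LWZ}.

\begin{lemma}\label{L:fluid}
There is $c_1>0$ such that, if $\ep\le c_1$, every normalized accessible state with $\CD\le c_1$ satisfies
\[
\CD-\frac1{8\pi}\|\nabla\delta V\|_{L^2}^2\ge c_1\CD .
\]
\end{lemma}

\begin{proof}
Suppose not. Then there are $\ep_n\to0$ and normalized states with $0<t_n^2=\CD\to0$ and $\frac1{8\pi}\|\nabla\delta V\|_{L^2}^2\ge(1-\frac1n)t_n^2$.

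\textit{Step 1. The limit.} Write $\delta\rho=t_n\tilde\rho_n+\rho_n'$, where $t_n\tilde\rho_n$ is the restriction of $\delta\rho$ to $\{|x|\le2R,\ |\delta\rho|\le1\}$. By Lemma \ref{L:d}(i), $\tilde\rho_n$ is bounded in $L^2$, while
\[
\|\rho_n'\|_{L^1}=O(t_n^2),\qquad\|\rho_n'\|_{L^{6/5}}=O(t_n^{5/3}).
\]
Along a subsequence $\tilde\rho_n\rightharpoonup\tilde\rho$. The second bound in Lemma \ref{L:d}(i) shows that $\tilde\rho=0$ outside $S_\mu$. The map $f\mapsto\nabla|x|^{-1}*f$ into $L^2$ is bounded on $L^{6/5}$ and compact on $L^2(|x|\le2R)$. Hence $\nabla\delta V/t_n\to\nabla\tilde V$ in $L^2$, and
\[
\frac1{8\pi}\|\nabla\tilde V\|_{L^2}^2\ge1 .
\]
In particular $\tilde\rho\ne0$.

By Lemma \ref{L:d}(ii) we may also assume $\delta\sigma/t_n\rightharpoonup\tilde\sigma$ in $L^2_{\rm loc}(S_\mu)$. On a compact subset of $S_\mu$, the set where $|\delta\rho|+|\delta\sigma|$ exceeds a given positive number has measure $O(t_n^2)$. Removing this set does not change the weak limits. The expansion in Lemma \ref{L:d}(ii) and weak lower semicontinuity then give
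\[
\frac12\int_{S_\mu}\big[\Phi''(\rho_\mu)\tilde\rho^2+\Theta(\rho_\mu)(\tilde\rho-\tilde\sigma)^2\big]dx\le1 .
\]
Consequently,
\begin{equation}\label{Q0}
\langle L_\mu\tilde\rho,\tilde\rho\rangle+\int\Theta(\rho_\mu)(\tilde\rho-\tilde\sigma)^2dx\le0 .
\end{equation}
Conservation of mass and \eqref{norm} give $\int\tilde\rho=0$ and $\int x\tilde\rho=0$. Conservation of $\int\rho f(\sigma)$ and Lemma \ref{L:d}(iv) give
\begin{equation}\label{cas}
\int\big(f(\rho_\mu)\tilde\rho+\rho_\mu f'(\rho_\mu)\tilde\sigma\big)dx=0
\end{equation}
for every smooth $f$ vanishing near $0$.

\textit{Step 2. Positivity of the limiting form.} The form \eqref{Q0} is the sum of its values on the spherical means of $(\tilde\rho,\tilde\sigma)$ and on the remainder. By (AL) and $\int x\tilde\rho=0$, the second value is positive unless $\tilde\rho$ is radial, and it is nonnegative in any case.

For the first value, define $\xi(r)$ by $4\pi r^2\rho_\mu\xi=-\int_{|x|<r}\tilde\rho\,dx$. The spherical mean of $\tilde\rho$ is $-\dv(\rho_\mu\xi e_r)$. By \eqref{cas}, the spherical mean of $\tilde\sigma$ is $-\xi\rho_\mu'$. Using $p(\rho_\mu)'=-\rho_\mu V_\mu'$, we find that the first value is
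\[
\int\Big[\Gamma p(\rho_\mu)\big(\dv(\xi e_r)\big)^2-2\rho_\mu V_\mu'\,\xi\dv(\xi e_r)-\big(\rho_\mu'V_\mu'+4\pi\rho_\mu^2\big)\xi^2\Big]dx .
\]
Integrate by parts twice, using $(r^2V_\mu')'=4\pi r^2\rho_\mu$. The result is Eddington's form
\begin{equation}\label{edd}
\int\Big[\Gamma p(\rho_\mu)\,r^2\big|(\xi/r)'\big|^2+(3\Gamma-4)\frac{\rho_\mu V_\mu'}r\xi^2\Big]dx .
\end{equation}
The boundary terms are bounded by $Cr\rho_\mu\xi^2$, and they vanish in the limit. Indeed, by the Cauchy--Schwarz inequality $(\int_{|x|<r}\tilde\rho)^2=o(r^3)$ as $r\to0$. As $r\to R$ the same quantity is $o(\rho_\mu(r))$, because $\int\tilde\rho=0$ and $\int_r^R\Phi''(\rho_\mu)^{-1}dr'\le C\rho_\mu(r)$.

Since $\Gamma>\frac43$, \eqref{edd} is positive unless $\xi=0$. Thus \eqref{Q0} forces $\tilde\rho=0$, a contradiction.
\end{proof}

\subsection{Coercivity of the magnetic energy}

\begin{lemma}\label{L:mag}
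There are $c_2,C_2>0$ with the following property. Let $\ep\le c_2$ and $\kappa\in(0,1]$. Consider a normalized accessible state with $\rho\ge\kappa$ on $\supp b$, $\CD\le c_2\kappa$ and $\|\delta b\|_{L^2}\le c_2$. Then
\[
\sup_{\alpha\in C_c^\infty(\Omega_\ep)}\CR(\alpha)\ge c_2\|\delta b\|_{L^2}^2-C_2\CD .
\]
\end{lemma}

\begin{proof}
Suppose not. Then there are $\ep_n\to0$, numbers $\kappa_n$, and states with $\CD/\kappa_n\to0$ and $t_n=\|\delta b\|_{L^2}\to0$, such that
\begin{equation}\label{contra}
\CR(\alpha)\le t_n^2/n-n\CD\quad\text{for all }\alpha .
\end{equation}
Here $(t_n,\CD)\ne(0,0)$, since otherwise $\CR(0)=0$ and the conclusion holds.

\textit{Step 1. The field stays near the layer.} On $\supp b$ we have $\sigma_2\le\sigma\le\sigma_1$, because the field is frozen into the gas. Let $\mathcal O$ be any neighborhood of $\overline\Omega$. For large $n$, $|\delta\sigma|$ is bounded below on $\supp b\setminus\mathcal O$. Lemma \ref{L:d}(iii) gives
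\begin{equation}\label{meas}
|\supp b\setminus\mathcal O|\le C_{\mathcal O}\,\CD/\kappa_n\to0 .
\end{equation}
In particular $\supp\delta b$ has bounded measure, so $|H(\delta b)|\le Ct_n^2$ by \eqref{H}.

\textit{Step 2. Expansion of $\CR$.} Fix $\alpha_0\in C_c^\infty(\Omega)$ and take $\alpha=t_n\alpha_0$. By Lemma \ref{L:d},
\[
\|\delta\sigma\|_{L^2(\Omega_\ep)}+\|\delta\rho\|_{L^1(\Omega_\ep)}\le C\sqrt\CD .
\]
The fourth term in \eqref{R} is thus $O(t_n\sqrt\CD)$. Outside $\Omega_\ep$ we have $\CT=\rho\Lambda(\sigma)$, which is $O(d)$ by Lemma \ref{L:d}(iv). In $\Omega_\ep$, Taylor's formula and Lemma \ref{L:mult}(i) give
\[
\CT=-\tfrac12\rho_\ep\big(w(\sigma_\ep)+o(1)\big)\alpha^2+O\big((|\delta\rho|+|\delta\sigma|)(|\delta\sigma|+|\alpha|)\big).
\]
Altogether,
\begin{equation}\label{Rexp}
\begin{split}
\CR(t_n\alpha_0)={}&\frac{t_n^2}2-\frac\lambda2H(\delta b)+t_n\int\alpha_0\,\delta b\cdot\nabla\sigma_\ep\,dx-\frac{t_n^2}2\int\rho_\mu w(\rho_\mu)\alpha_0^2\,dx\\
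&+o(t_n^2)+O(\CD+t_n\sqrt\CD).
\end{split}
\end{equation}
For $\alpha_0=0$ this gives $\CR(0)\ge-C(t_n^2+\CD)$. Comparing with \eqref{contra}, we conclude that $t_n>0$ and $\CD=o(t_n^2)$.

\textit{Step 3. The limit.} Along a subsequence, $\beta_n=\delta b/t_n$ converges weakly in $L^2$ to a divergence free field $\beta$ with $\|\beta\|_{L^2}\le1$. By \eqref{meas} and H\"older's inequality, $\beta_n\to0$ in $L^{6/5}(\R^3\setminus\mathcal O)$ for each $\mathcal O$. Hence $\beta$ vanishes outside $\Omega$, and $H(\beta_n)\to H(\beta)$ by \eqref{H}. Dividing \eqref{Rexp} by $t_n^2$ and using \eqref{contra}, we get
\[
\frac12-\frac\lambda2H(\beta)+\int\Big(\alpha_0\rho_\mu'\beta_r-\frac12\rho_\mu w(\rho_\mu)\alpha_0^2\Big)dx\le0 .
\]
By the definition of $w$, the supremum of the integral over $\alpha_0$ is $\frac12\int\omega\beta_r^2$. Therefore
\[
Q(\beta)\le\|\beta\|_{L^2}^2-1\le0 .
\]
Proposition \ref{P:gs} shows that $\|\beta\|_{L^2}=1$ and $\beta=\sum_ik_ib^i$.

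By \eqref{norm}, $\mathbf m(\beta)\times e_3=0$, so $k_1=k_2=0$. Conservation of helicity gives $2H(b_\ep,\delta b)+H(\delta b)=0$, and in the limit $H(b_0,\beta)=0$. Since $H(b_0)>0$, also $k_3=0$. This contradicts $\|\beta\|_{L^2}=1$.
\end{proof}

\subsection{Linear and nonlinear stability}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Consider first a normalized state that satisfies the assumptions of Lemmas \ref{L:fluid} and \ref{L:mag}. Proposition \ref{P:key} gives
\begin{equation}\label{final}
E-E_\ep\ge(c_1-C_2\ep^2)\CD+c_2\ep^2\|\delta b\|_{L^2}^2\ge c\big(\CD+\|B-B_\ep\|_{L^2}^2\big)
\end{equation}
for $\ep\le\ep_0$. The constants $\ep_0$ and $c$ do not depend on $\kappa$.

Now fix $\ep$ and $\kappa$, and let $\dist\le\delta$. After a rigid motion, $\CD+\|B-B_\ep\|_{L^2}^2\le2\delta^2$. By Lemma \ref{L:d}(i), $\|\delta\rho\|_{L^1}\le C\delta$. For small $|y|$, the map $y\mapsto\int\chi(x-y)(x-y)\rho(x)\,dx$ is thus $C^1$ close to $-y\int\rho_\ep$. It has a zero, which tends to $0$ with $\delta$. We translate the state so that the first condition in \eqref{norm} holds. A small rotation then aligns $\mathbf m(b)$ with $e_3$, and it preserves the first condition.

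These motions change $\CD$ and $\|\delta b\|_{L^2}$ by amounts that tend to zero with $\delta$. For $\CD$, note that $\int W$ is invariant, while the other terms in \eqref{d} are affine in $(\rho,\sigma)$. The coefficient of $\rho$ is bounded and uniformly continuous, and the other coefficients are continuous with compact support.

Hence \eqref{final} applies to the moved state if $\delta$ is small. Its energy is unchanged, and the right side of \eqref{final} is at least $c\dist^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(i) Apply \eqref{final} to the states given by $\eta=\mathrm{id}+s\xi$, after normalization. By the implicit function theorem, the normalizing motion has the form $\mathrm{id}-sZ+o(s)$ for an infinitesimal rigid motion $Z$. The normalized field is then
\[
B_\ep+s\curl\big((\xi-Z)\times B_\ep\big)+o(s)\quad\text{in }L^2 .
\]
Also $E-E_\ep=\frac12s^2\delta^2E(\xi)+o(s^2)$. Letting $s\to0$ proves \eqref{lin}.

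By the Appendix, the linearized system is $\xi_{tt}+\mathcal L\xi=0$, where $\mathcal L\ge0$ is the self-adjoint operator of the form $\delta^2E$. So there are no growing modes. Inequality \eqref{lin} extends to the form domain by closure. The stated bounds follow from the conservation of $\int\rho_\ep|\xi_t|^2+\delta^2E(\xi)$.

(ii) The states remain accessible, and $\dist$ is continuous in $t$. As long as $\dist\le\delta$, inequality \eqref{main} and the energy inequality give
\[
\frac12\int\rho|u|^2+c\dist^2\le\mathcal E_0<c\delta^2 .
\]
Hence $\dist$ never reaches $\delta$.
\end{proof}

\subsection{Instability of barotropic stars}

The unstable motion leaves the field unchanged and lets the gas slide along the field lines.

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\psi=\Phi'(\rho)+V$. The equilibrium equation is $\rho\nabla\psi=(\curl B)\times B$ in $S$. Let $X=L^2(S,\Phi''(\rho)dx)$, and let $L$ be the bounded form on $X$ defined like $L_\mu$, with $\rho$ in place of $\rho_\mu$. Both $1/\Phi''(\rho)$ and $\Phi''(\rho)\partial_i\rho=\partial_i\psi-\partial_iV$ are bounded. Hence $\partial_i\rho\in X$ and $L\partial_i\rho=\partial_i\psi$. With $\mathsf M=-\nabla^2\log\rho$,
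\begin{align*}
\sum_{i=1}^3\langle L\partial_i\rho,\partial_i\rho\rangle&=\int\nabla\log\rho\cdot\dv\Big(B\otimes B-\frac12|B|^2\,\mathrm{Id}\Big)dx\\
&=\int\Big(B\cdot\mathsf MB-\frac12|B|^2\operatorname{tr}\mathsf M\Big)dx .
\end{align*}
This is negative by (b). Fix $i$ with $\langle L\partial_i\rho,\partial_i\rho\rangle<0$.

Consider displacements $\xi=\rho^{-1}(fB+Y)$, with $f\in C_c^\infty(S)$ and a vector field $Y\in C_c^\infty(S\setminus\supp B)$. They satisfy $\xi\times B=0$ and $\xi\cdot\nabla\psi=0$. The flow of $\xi$ therefore leaves $B$ unchanged, and it transports the density by $\partial_s\rho=-\dv(\rho\xi)$. At a critical point, the second variation may be computed along this flow. With $\tilde\rho=-B\cdot\nabla f-\dv Y$, we get
\[
\delta^2E(\xi)=\langle L\tilde\rho,\tilde\rho\rangle-\int\psi\dv(\tilde\rho\,\xi)\,dx=\langle L\tilde\rho,\tilde\rho\rangle .
\]
An element of $X^*$ that annihilates all these $\tilde\rho$ is a function of the kind described in (a), so it is even. It therefore annihilates the odd function $\partial_i\rho$. By the Hahn--Banach theorem, $\partial_i\rho$ is a limit in $X$ of such $\tilde\rho$. Thus $\delta^2E(\xi)<0$ for some $\xi$.
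\end{proof}

\subsection{Examples}\label{S:ex}

1. Polytropic stars of monatomic gas

Take $\Gamma=\frac53$ and $p(\rho)=\rho^\gamma$ with $\frac65<\gamma<\frac53$. This includes Eddington's standard model, $\gamma=\frac43$. Conditions \eqref{p} and \eqref{schw} hold for every center density. Hence each of these stars carries stable fields in every layer $0<r_1<r<r_2<R$. Since $\lambda$ may be arbitrarily large, the toroidal energy may exceed the poloidal energy by any factor, provided the field is weak enough. This agrees with the simulations in \cite{Bra}.

\medskip
2. Twisted tori in barotropic stars

Let an equilibrium be axisymmetric, with $\rho$ even in $x_3$. Suppose that almost every point of $\supp B$ lies on a flux torus which is symmetric about the equator and on which the field lines are dense. Suppose also that each component of $S\setminus\supp B$ is symmetric about the equator. A function $f$ as in (a) is then constant on almost every such torus and on each such component. These sets are invariant under $x\mapsto-x$, so (a) holds.

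For a spherical density, put $\mathsf h=-\rho'/\rho$. The eigenvalues in (b) are $\mathsf h'$, $\mathsf h/r$, $\mathsf h/r$, so (b) reads $0<r\mathsf h'<2\mathsf h$. For every star $\rho_\mu$ this holds in a central ball, since $\mathsf h$ vanishes linearly at the center. It persists under $C^2$ small deformations. In such a core all these twisted tori are unstable if the gas is barotropic. If the gas satisfies \eqref{schw} instead, Theorem \ref{T1} places stable fields in the same core.

\section{Appendix: Lagrangian formulation and conserved quantities}

Take the equilibrium as the reference configuration. For the state \eqref{acc}, the potential energy is
\[
E(\eta)=\int_{S_\ep}\Big(\frac{P_\ep J^{1-\Gamma}}{\Gamma-1}+\frac{|D\eta\,B_\ep|^2}{2J}\Big)dy-\frac12\iint\frac{\rho_\ep(y)\rho_\ep(y')}{|\eta(y)-\eta(y')|}\,dy\,dy' .
\]
Equations \eqref{mhd1} and \eqref{mhd3} say that \eqref{acc} holds with $\eta$ the flow map. Equation \eqref{mhd2} becomes $\rho_\ep\eta_{tt}=-E'(\eta)$, and the total energy is $\frac12\int\rho_\ep|\eta_t|^2+E(\eta)$.

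The function $E$ is smooth along $\eta=\mathrm{id}+s\xi$, and its first variation vanishes. The linearized equation is $\xi_{tt}+\mathcal L\xi=0$, where $\int\rho_\ep\,\xi\cdot\mathcal L\xi=\delta^2E(\xi)$. Since $P_\ep$ and $\nabla P_\ep$ are $O(\rho_\ep)$, and $B_\ep$ has compact support in the star, $\mathcal L$ maps smooth fields to bounded ones. It is thus a densely defined symmetric operator in $L^2(\rho_\ep dy)$. It is nonnegative by \eqref{lin}, and we use its Friedrichs extension.

Three conservation laws were used above. First, $\int\rho f(\sigma)\,dx$ does not depend on $\eta$, by a change of variables. Second, \eqref{acc} and the chain rule give
\[
\frac{B\cdot\nabla\sigma}\rho\circ\eta=\frac{B_\ep\cdot\nabla\sigma_\ep}{\rho_\ep}.
\]
Third, let $\mathbf A$ be a vector potential of $B$. Its pullback $\eta^*\mathbf A$ is a vector potential of $B_\ep$ on a ball that contains $\supp B_\ep$ and lies in $S_\ep$. On this ball any two vector potentials differ by a gradient. Hence
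\[
H(B)=\int\mathbf A\cdot B\,dx=\int\eta^*\mathbf A\cdot B_\ep\,dy=H(B_\ep).
\]

\end{document}
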